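\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\sH}{\mathscr H}
\newcommand{\bh}{\mathbf h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\red}{\mathrm{red}}
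\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rk}

\title{Freeness and All the Heights Do Not Determine\\ the Exceptional Set in Manin's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Peyre's freeness and his ``all the heights'' count, even when used together, cannot replace the thin exceptional set in Manin's conjecture. On the smooth Fano variety $\Hilb^3(\Pj^3)$, the number of free points with prescribed multiheight exceeds the predicted order of magnitude in every interior direction. In one direction the freeness can be taken arbitrarily close to one. We also count rational points on the Fano variety of collinear triples in $\Pj^{n-1}$, for $n\ge7$. Planes whose shape lies deep in the cusp multiply Peyre's constant by $1+2\sqrt3/(n+2)$. The additional points avoid the geometric exceptional set of Lehmann, Sengupta and Tanimoto, so their conjecture is false in its published form.
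\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the rational points that must be discarded in Manin's conjecture.

\subsection{Motivation and related work}

We begin with Grassmannians, where nothing has to be discarded. For a subspace $W\subset\Q^n$, put $\Lambda_W=W\cap\Z^n$ and $H(W)=\covol(\Lambda_W)$. For planes, Schmidt's theorem \cite{Sch68} reads
\begin{equation}\label{eq:schmidt}
 \#\{W:\dim W=2,\ H(W)\le A\}\sim c_GA^n,\qquad
 c_G=\frac{n-1}{4\pi}\,\frac{V_nV_{n-1}\,\zeta(2)}{\zeta(n)\zeta(n-1)},
\end{equation}
where $V_j$ is the volume of the unit ball in $\R^j$. Horesh and Karasik \cite{HK23} proved that the shapes of $\Lambda_W$ and $\Z^n/\Lambda_W$ equidistribute. Browning, Horesh and Wilsch \cite{BHW22} showed that almost all points of a Grassmannian are free in the sense of Peyre. Di \cite{Di26} extended both results to number fields, and counted subspaces whose height bound grows at a controlled rate in the cusp of the shape space.

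The results on freeness test a general proposal. Let $X$ be a smooth Fano variety over $\Q$ with a rational point and an anticanonical height $H$. The conjecture of Manin and Peyre \cite{FMT89,Pey95,Pey03} asserts that
\begin{equation}\label{eq:manin}
 \#\{x\in X(\Q)\setminus Z:H(x)\le B\}\sim c_XB(\log B)^{\rk\Pic X-1}
\end{equation}
for some thin set $Z$, where $c_X$ is Peyre's constant. Batyrev and Tschinkel \cite{BT96} showed that a proper closed subset does not always suffice. The conjecture does not say what $Z$ is, and two answers have been proposed.

The first is due to Peyre and uses only invariants of the point $x$. One keeps the points whose tangent lattice is not too skew, the \emph{free} points \cite{Pey17}, and one prescribes the heights for \emph{all} line bundles at once \cite{Pey21}. There is positive evidence for hypersurfaces \cite{BS20}, toric varieties \cite{Bon24} and flag varieties \cite{HdS25}. Sawin \cite{Saw20} proved that freeness alone is insufficient: on $\Hilb^2(\Pj^n)$, a thin set of free points is as large as the main term. He also observed that the second device removes this set. He raised the possibility that freeness accounts for all accumulating subvarieties and the multiheight for all accumulating covers.

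The second answer is due to Lehmann, Sengupta and Tanimoto \cite[\S5]{LST22}. They define a set $Z_{\mathrm{geom}}$ through the birational invariants of maps to $X$, prove that it lies in a thin set, and conjecture that \eqref{eq:manin} holds with $Z=Z_{\mathrm{geom}}$. Gao \cite{Gao26} studies this set for Fano threefolds. Over function fields, the later formulation of Lehmann and Tanimoto \cite[\S4]{LT26a} also treats certain non-Galois covers as exceptional. The same authors have recently given a counterexample to Manin's conjecture in the larger class of almost Fano varieties \cite{LT26b}.

\paragraph{Our work.}
We show that both answers fail for smooth Fano varieties over $\Q$. Theorem~\ref{thm:hilb} shows that freeness and all the heights together can give the wrong order of magnitude. Theorem~\ref{thm:count} gives exact asymptotics on a projective bundle over a Grassmannian, where the cusp contributes to the main term. Theorem~\ref{thm:thin} shows that $Z_{\mathrm{geom}}$ misses this contribution.

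Neither example contradicts the existence of some thin set $Z$ in \eqref{eq:manin}. Both have Picard rank two, and we do not know whether freeness suffices in Picard rank one.

\subsection{Main theorems}

Fix an adelic metric on the tangent bundle of $X$. For $x\in X(\Q)$, it makes $T_xX$ a Euclidean lattice, and $h(x)=-\log\covol(T_xX)$ is a logarithmic anticanonical height. Let $\mu_{\min}$ denote the minimal slope, recalled in Section~\ref{sec:slopes}. When $h(x)>0$, the freeness of $x$ is
\[
 \ell(x)=\max\Bigl\{0,\frac{\dim X\cdot\mu_{\min}(T_xX)}{h(x)}\Bigr\}\in[0,1].
\]
Peyre's empirical formula \cite[\S6]{Pey17} replaces $Z$ in \eqref{eq:manin} by the set where $\ell(x)<\varepsilon(B)$, for a function $\varepsilon$ tending slowly to zero.

Adelic metrics on a basis of $\Pic X$ give a multiheight $\bh:X(\Q)\to\Pic(X)_\R^\vee$. Let $u$ be an interior point of the dual of the effective cone, let $\cD$ be a compact polyhedron with nonempty interior, and put $\cD_B=\cD+(\log B)u$. Peyre \cite[Question~4.8]{Pey21} asks whether the number of points with $\bh(x)\in\cD_B$ is asymptotic to
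\begin{equation}\label{eq:peyre}
 \mathcal M_X(\cD_B)=\tau_XB^{\langle-K_X,u\rangle}\int_{\cD}e^{\langle-K_X,y\rangle}\,dy .
\end{equation}
Here $\tau_X$ is the Tamagawa number, and $dy$ gives the lattice $\Pic(X)^\vee$ covolume one. The Brauer factors are omitted because our varieties are rational.

Let $\sH=\Hilb^3(\Pj^3)$. It is a smooth Fano variety of dimension nine and Picard rank two. Its effective cone is spanned by two classes $L$ and $\delta$ with $-K_\sH=4L+3\delta$; see Proposition~\ref{prop:hilb-geometry}. Write $\bh=(h_L,h_\delta)$, and for $u=(u_1,u_2)$ with $u_1,u_2>0$ put
\[
 \ell_u=\frac{9\min\{4u_1/7,\ 3u_2/2\}}{4u_1+3u_2}.
\]
Thus $\ell_u>0$ for every $u$, and $\ell_u=1$ for $u=(21,8)$.

\begin{theorem}\label{thm:hilb}
Fix any adelic metrics on $\sH$. There is $M>0$ such that the following estimates hold as $B\to\infty$, for every dense open subset $\mathscr U\subset\sH$ and every $\varepsilon>0$.
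\begin{enumerate}
\item For all $u_1,u_2>0$ and every $\cD\supset[-M,M]^2$,
\[
 \#\{x\in\mathscr U(\Q):\bh(x)\in\cD_B,\ \ell(x)\ge\ell_u-\varepsilon\}
 \gg_{u,\varepsilon}B^{\langle-K_\sH,u\rangle}\log B.
\]
\item We have
\[
 \#\{x\in\mathscr U(\Q):h(x)\le\log B,\ \ell(x)\ge1-\varepsilon\}\gg_\varepsilon B(\log B)^2.
\]
\end{enumerate}
\end{theorem}

In each case the count exceeds the prediction by at least a factor of order $\log B$.

For the second example, let $n\ge7$ and let $S$ be the tautological bundle on $\Gr(2,n)$. Let
\[
 X_n=\Pj(\Sym^3S^\vee)
\]
be the bundle of lines in $\Sym^3S^\vee$. It parametrizes collinear subschemes of length three in $\Pj^{n-1}$, and it is a smooth Fano variety of dimension $2n-1$. A rational point is a pair $x=(W,\pm f)$, where $W\subset\Q^n$ is a plane and $f$ is a primitive integral cubic form on $\Lambda_W$. If $f=\sum g_is^{3-i}t^i$ in orthonormal coordinates on $W_\R$, put
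\[
 \|f\|^2=g_0^2+\tfrac13g_1^2+\tfrac13g_2^2+g_3^2,\qquad
 H_1(x)=H(W),\qquad H_2(x)=H(W)^{3/2}\|f\|.
\]
This norm does not depend on the orthonormal coordinates. The function $H=H_1^nH_2^4$ is an anticanonical height. In the coordinates $\bh=(\log H_1,\log H_2)$, the dual of the effective cone is the positive quadrant.

Let $X_n^\circ$ be the open set where $f$ has nonzero discriminant. Divide $X_n^\circ(\Q)$ into $X^\irr$ and $X^\red$ according to whether $f$ is irreducible over $\Q$. The set $X^\red$ is thin.

\begin{theorem}\label{thm:count}
Let $n\ge7$. Peyre's constant for $X_n$ and $H$ is $c_{X_n}=3\pi^2c_G/(4\zeta(4))$, and the following statements hold as $B\to\infty$.
\begin{enumerate}
\item For all $u_1,u_2>0$,
\begin{align*}
 \#\{x\in X^\irr:\bh(x)\in\cD_B\}&=(1+o(1))\,\mathcal M_{X_n}(\cD_B),\\
 \#\{x\in X^\red:\bh(x)\in\cD_B\}&=
 \begin{cases}
 (\sqrt3+o(1))\,\mathcal M_{X_n}(\cD_B),&u_1>2u_2,\\
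 o(\mathcal M_{X_n}(\cD_B)),&u_1<2u_2.
 \end{cases}
\end{align*}
\item If $u_1>2u_2$, every $x\in X_n^\circ(\Q)$ with $\bh(x)\in\cD_B$ satisfies
\[
 \ell(x)\ge\frac{(2n-1)(u_1-2u_2)}{2nu_1+8u_2}-o(1).
\]
\item We have
\begin{align*}
 \#\{x\in X^\irr:H(x)\le B\}&\sim c_{X_n}B\log B,\\
 \#\{x\in X^\red:H(x)\le B\}&\sim\frac{2\sqrt3}{n+2}\,c_{X_n}B\log B.
\end{align*}
\end{enumerate}
\end{theorem}

We now recall the invariants of \cite{LST22}. Let $Y$ be smooth, projective and geometrically integral, and let $g:Y\to X$ be generically finite onto its image. The map is \emph{thin} if it is not birational onto $X$. Put $D_g=K_Y-g^*K_X$ and
\[
 a(Y)=\min\{t:K_Y-tg^*K_X\text{ is pseudoeffective}\}.
\]
Suppose that $a(Y)=1$. Let $\cF(Y)$ be the cone of nef curve classes $\gamma$ on $Y$ with $D_g\cdot\gamma=0$, and let $b(Y)$ be its dimension. The map $g$ is \emph{adjoint rigid} if $D_g$ has Iitaka dimension $\kappa(D_g)=0$. It is \emph{face contracting} if $g_*$ is not injective on $\cF(Y)$.

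The set $Z_{\mathrm{geom}}$ is a union of sets $g(Y(\Q))$, and we need two features of its definition. Every $g$ that occurs is thin and has $(a(Y),b(Y))\ge(1,\rk\Pic X)$ in the lexicographic order. A dominant adjoint rigid map for which equality holds occurs only if it is face contracting.

\begin{theorem}\label{thm:thin}
Let $n\ge7$, and let $g:Y\to X_n$ be a thin map whose image meets $X_n^\circ$. Then $a(Y)\le1$. If $a(Y)=1$ and $b(Y)\ge2$, then $b(Y)=2$, and $g$ is dominant of degree three, adjoint rigid, and not face contracting.
\end{theorem}

\begin{corollary}\label{cor:lst}
For $n\ge7$, the set $Z_{\mathrm{geom}}\subset X_n(\Q)$ does not meet $X_n^\circ$, and
\[
 \liminf_{B\to\infty}\frac{\#\{x\in X_n(\Q)\setminus Z_{\mathrm{geom}}:H(x)\le B\}}{c_{X_n}B\log B}\ge1+\frac{2\sqrt3}{n+2}.
\]
Hence the conjecture of \cite[\S5]{LST22} fails for $X_n$.
\end{corollary}

\subsection{Idea of the proof}

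A cover can carry as many points as $X$ when its ramification divisor is rigid. The relevant points have bounded height with respect to that divisor. For a Galois cover, they then have bounded height with respect to the branch divisor, and their multiheights stay near the boundary of the cone. This is why all the heights remove Sawin's set.

We use non-Galois triple covers, obtained by marking one point of a triple. Such a cover ramifies when the marked point collides with another point, and it is unramified when the other two collide. A rational point can therefore avoid the ramification divisor while its discriminant is large.

On $\sH$, this construction gives an \'etale map from an open subset of $\Hilb^2(\Pj^3)\times\Pj^3$ whose complement has codimension two. The product has Picard rank three. Fixing two heights leaves a third to vary, and this produces the extra logarithm. The comparison of tangent lattices away from ramification is the method of \cite{Saw20}, which also suggests counting on $\Hilb^2$ by fibring over the Grassmannian.

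On $X_n$, we count cubic forms on each plane. Suppose that the normalized lattice of $W$ has a shortest vector of length about $1/T$. Then it carries about $T^6$ nondegenerate forms with $H_2\le T$, instead of the usual $T^4$, and all of them vanish at the short vector. Such planes have density about $T^{-2}$, so they contribute to the main term although they disappear in the limiting shape distribution. The concentration of reducible forms in the cusp goes back to Davenport \cite{Dav51}, and such orbits are counted in \cite{SSSW21}. Disconnected \'etale algebras play a similar role in the stacky forms of Malle's conjecture \cite{DY22,LS24}.

For Theorem~\ref{thm:thin}, we use the vector fields of $\mathrm{GL}_n$ to construct sections of $D_g$. Rigidity then leaves only three possibilities for the image of $g$, and their covers can be listed.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects estimates for slopes and for planes in the cusp. Section~\ref{sec:hilb} constructs the free points on $\sH$. Section~\ref{sec:collinear} counts points on $X_n$, and Section~\ref{sec:thin} classifies its adjoint rigid maps. The main theorems are deduced in Section~\ref{sec:proofs}.

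\section{Slopes, heights, and lattice counting}\label{sec:prelim}

Implied constants may depend on $n$ and on the fixed metrics.

\subsection{Slopes and \'etale maps}\label{sec:slopes}

The slope of a nonzero Euclidean lattice $\Lambda$ is $-\log\covol(\Lambda)/\rk\Lambda$. Its minimal slope $\mu_{\min}(\Lambda)$ is the least slope of a nonzero torsion-free quotient. We use two standard facts.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item If $\Lambda_\Q$ is spanned by lattice vectors of length at most $\lambda$, then $\mu_{\min}(\Lambda)\ge-\log\lambda$. This is Hadamard's inequality in each quotient.
\item If $\Lambda'\subset\Lambda$ is primitive, then $\mu_{\min}(\Lambda)\ge\min\{\mu_{\min}(\Lambda'),\mu_{\min}(\Lambda/\Lambda')\}$. To see this, filter a quotient of $\Lambda$ by the saturated image of $\Lambda'$.
\end{enumerate}
A change of adelic metric on a projective variety changes slopes and logarithmic heights by $O(1)$.

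\begin{lemma}\label{lem:etale}
Let $X,Y$ be smooth projective varieties over $\Q$, let $U\subset Y$ be open, and let $\phi:U\to X$ be \'etale. Let $\Omega\subset U(\A_\Q)$ be compact. For $y\in U(\Q)\cap\Omega$,
\[
 \mu_{\min}(T_{\phi(y)}X)=\mu_{\min}(T_yY)+O(1).
\]
If $N,N'$ are line bundles on $X,Y$ with $\phi^*N\simeq N'|_U$, then also $h_N(\phi(y))=h_{N'}(y)+O(1)$.
\end{lemma}

\begin{proof}
The map $\phi$ and the isomorphisms $TU\simeq\phi^*TX$ and $N'|_U\simeq\phi^*N$ spread out over $\Z[1/m]$ for some $m$. Enlarge $m$ so that, for $p\nmid m$, the metrics come from these models and the $p$-component of $\Omega$ consists of integral points of $U$. The isomorphisms are then isometries at all such $p$. At the finitely many other places, they and their inverses have bounded norm by compactness.
\end{proof}

\begin{lemma}\label{lem:projective}
Let $m\ge2$, $R\ge1$ and $0<\eta\le1$. With $O_m(\eta^{m-1}R^m)$ exceptions, every primitive $z\in\Z^m$ with $|z|\le R$ satisfies
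\[
 \mu_{\min}(T_{[z]}\Pj^{m-1})\ge\log|z|+\frac{\log R}{m-1}-O_{m,\eta}(1).
\]
\end{lemma}

\begin{proof}
Discard the vectors $z$ orthogonal to a primitive $k\in\Z^m$ with $|k|\le\eta R^{1/(m-1)}$. The lattice $k^\perp\cap\Z^m$ has covolume $|k|$. It is spanned over $\Q$ by the vectors $k_ie_j-k_je_i$, which have length at most $R$. It therefore has $O(R^{m-1}/|k|)$ points of length at most $R$. Summing over $k$ bounds the number of exceptions.

For any other $z$, the first minimum of $z^\perp\cap\Z^m$ exceeds $\eta R^{1/(m-1)}$. By transference, all successive minima of its dual $\Z^m/\Z z$ are $O(\eta^{-1}R^{-1/(m-1)})$. Apply (S1) to $T_{[z]}\Pj^{m-1}=\Hom(\Z z,\Z^m/\Z z)$.
\end{proof}

\subsection{Planes in the cusp}

For a plane $W\subset\Q^n$, let $\widehat\Lambda_W=H(W)^{-1/2}\Lambda_W$, and let $r(W)$ be the length of its shortest nonzero vector. This lattice has covolume one, so $r(W)\ll1$. Put
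\[
 N(A,\rho)=\#\{W:H(W)\le A,\ r(W)\le\rho\}.
\]
The upper bound below is a case of the cusp estimates in \cite[\S6]{Di26}. We also need an asymptotic formula that remains valid when $\rho$ is a negative power of $A$.

\begin{lemma}\label{lem:cusp}
Let $n\ge4$.
\begin{enumerate}
\item For all $A,\rho>0$, we have $N(A,\rho)\ll\rho^2A^n$. If $\rho^2A<1$, then $N(A,\rho)=0$.
\item Uniformly for $0<\rho<1$, as $\rho^2A\to\infty$,
\[
 N(A,\rho)\sim\frac3\pi c_G\,\rho^2A^n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Nonzero vectors of $\Lambda_W$ have length at least one, which gives the vanishing. For $\rho\ge1$, the upper bound follows from \eqref{eq:schmidt}. Assume that $\rho<1$ and $R:=\rho A^{1/2}\ge1$.

A plane lattice of covolume one has at most one pair of primitive vectors of length less than one. Hence $N(A,\rho)$ counts pairs $(\pm v,\pm\bar w)$, with $v\in\Z^n$ and $\bar w\in\Z^n/\Z v$ primitive, such that
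\[
 |v|\le R,\qquad |v|/\rho^2\le|\bar w|\le A/|v|.
\]
Here we used $H(W)=|v||\bar w|$.

The lattice $\Z^n/\Z v$ has covolume $1/|v|$ and is generated by vectors of length at most one. Its covering radius is therefore $O(1)$. The number of its nonzero points of length at most $y$ is
\[
 V_{n-1}|v|y^{n-1}+O\bigl(|v|(y^{n-2}+1)\bigr),
\]
and this number is zero for $y<1/|v|$. Put $\kappa_m=V_m/(2\zeta(m))$. By M\"obius inversion, the number of primitive $\pm\bar w$ of length at most $y$ is
\[
 \kappa_{n-1}|v|y^{n-1}+O\bigl(|v|y^{n-2}+|v|^2y\bigr)\qquad(y\ge1).
\]
For $y\ge|v|$, the second error term is absorbed by the first. Thus
\[
 N(A,\rho)=\sum_{\substack{\pm v\text{ primitive}\\|v|\le R}}
 \Bigl(\kappa_{n-1}\bigl(A^{n-1}|v|^{2-n}-\rho^{2-2n}|v|^n\bigr)+O(A^{n-2}|v|^{3-n})\Bigr).
\]
The main terms sum to $O(\rho^2A^n)$ and the errors to $O(\rho^3A^{n-1/2})$, which proves (i).

There are asymptotically $\kappa_nR^n$ primitive pairs $\pm v$ of length at most $R$. As $R\to\infty$, partial summation gives
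\[
 N(A,\rho)\sim\kappa_n\kappa_{n-1}\Bigl(\frac n2-\frac12\Bigr)\rho^2A^n=\frac3\pi c_G\,\rho^2A^n.\qedhere
\]
\end{proof}

\section{Free points on the Hilbert scheme}\label{sec:hilb}

\subsection{Divisors and an \'etale map}

The scheme $\sH$ is smooth, projective and geometrically irreducible of dimension nine; see \cite{Che98}. Its nonreduced members supported at two points form an irreducible family of dimension eight, and those supported at one point form a family of dimension seven. Let $2\delta$ be the class of the closure of the first family. The reduced members form the quotient by $S_3$ of an open subset of $(\Pj^3)^3$, and this quotient has Picard rank one. Hence $\rk\Pic\sH\le2$.

Let $L_j$ be the line bundle whose fibre at a subscheme $Z$ is $\det H^0(Z,\cO_Z(j))$, and put $L=L_1$.

A subscheme of length two in $\Pj^3$ is cut out on a unique line $\Pj(W)$ by a quadratic form $q$. Thus
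\[
 Y:=\Hilb^2(\Pj^3)\times\Pj^3=\Pj(\Sym^2S^\vee)\times\Pj^3,
\]
where $S$ is the tautological bundle on $\Gr(2,4)$. Let $\sigma$ be the Pl\"ucker class, let $\xi$ be the class of $\cO(1)$ on the projective bundle, and let $\lambda$ be the hyperplane class of $\Pj^3$.

Let $U\subset Y$ be the set of $(W,q,Q)$ with $Q\notin\Pj(W)$. Its complement has codimension two, so $\Pic U=\Pic Y$. Taking the union with $Q$ defines
\[
 \phi:U\longrightarrow\sH.
\]
This map is \'etale, because disjoint subschemes deform independently. Its fibres have at most three points.

\begin{proposition}\label{prop:hilb-geometry}
\begin{enumerate}
\item We have $\phi^*L=\sigma+\lambda$ and $\phi^*\delta=\sigma+\xi$.
\item The classes $L,\delta$ form a basis of $\Pic(\sH)_\R$, and $-K_\sH=4L+3\delta$ is ample.
\item The effective cone is spanned by $L$ and $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
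For the subscheme $Z'=\{q=0\}$ we have $H^0(Z',\cO(1))=W^\vee$, which gives $\phi^*L$. The class $2\phi^*\delta$ is that of the discriminant of $q$. This is a map $\cO(-2\xi)\to(\det S^\vee)^{\otimes2}$, so (i) follows.

The two pullbacks are independent. Hence $L,\delta$ form a basis and $\phi^*$ is injective on $\Pic(\sH)_\R$. The relative Euler sequence gives
\[
 -K_Y=4\sigma+3(\sigma+\xi)+4\lambda=\phi^*(4L+3\delta).
\]
Since $\phi$ is \'etale, $-K_\sH=4L+3\delta$. Next, $H^0(Z',\cO(4))=\Sym^4W^\vee/q\Sym^2W^\vee$ gives $\phi^*L_4=7\sigma+3\xi+4\lambda$. Thus $L_4=-K_\sH$. The ideal of a subscheme of length three is $3$-regular, so quartic forms embed $\sH$ in a Grassmannian with Pl\"ucker class $L_4$. This proves (ii).

The class $\delta$ is effective, and three independent linear forms give a nonzero section of $L$. Moving $Q$ along a line disjoint from $\Pj(W)$ gives a complete curve in $U$ with $(L,\delta)$-degrees $(1,0)$. Moving $q$ in a pencil gives one with degrees $(0,1)$. Both families pass through a general point, so every effective divisor has nonnegative degree on both. This proves (iii).
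\end{proof}

\subsection{Construction of the points}

\begin{proposition}\label{prop:points}
For all sufficiently large $A,T,C$ with $C\ge A^{1/2}$, there is a set $\mathcal P(A,T,C)\subset U(\Q)$ with the following properties.
\begin{enumerate}
\item It has $\gg A^4T^3C^4$ elements. Sets belonging to distinct pairs $(A,T)$ of powers of two are disjoint.
\item For $y\in\mathcal P(A,T,C)$ and $x=\phi(y)$,
\begin{gather*}
 h_L(x)=\log(AC)+O(1),\qquad h_\delta(x)=\log T+O(1),\\
 \mu_{\min}(T_x\sH)\ge\min\bigl\{\log A,\ \tfrac32\log T,\ \tfrac43\log C\bigr\}-O(1).
\end{gather*}
\item For a proper closed subset $Z\subset\sH$, the proportion of these points with $\phi(y)\in Z$ is $O_Z(A^{-1/2}+T^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $W$, $q$ and $Q$ in turn.

Fix a small $\rho>0$, and take the planes $W\subset\Q^4$ with
\[
 A/2<H(W)\le A,\qquad r(W)>\rho,\qquad r(W^\perp)>\rho.
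\]
Since $H(W^\perp)=H(W)$, formula \eqref{eq:schmidt} and Lemma~\ref{lem:cusp}(i) give $\gg A^4$ such planes. Fix a reduced basis $v,w$ of each $\Lambda_W$. Both vectors have length $\asymp A^{1/2}$. The lattice $\Z^4/\Lambda_W$ is dual to $\Lambda_{W^\perp}$, so it and $\Lambda_W^\vee$ have bases of vectors of length $\asymp A^{-1/2}$. By (S1), the tangent lattice $\Lambda_W^\vee\otimes(\Z^4/\Lambda_W)$ of the Grassmannian has minimal slope at least $\log A-O(1)$.

In the basis $v,w$, an integral quadratic form on $\Lambda_W$ is a vector $q\in\Z^3$. Its intrinsic norm $\|q\|$ satisfies $H(W)\|q\|\asymp|q|$. Take the primitive $q$ with $T/2<|q|\le T$ that are not exceptions in Lemma~\ref{lem:projective}, for a small fixed $\eta$. There are $\gg T^3$ of them. The tangent lattice to the fibre of $\Pj(\Sym^2S^\vee)$ is $\Hom(\Z q,\Z^3/\Z q)$, with a norm comparable to the standard one. Its minimal slope is therefore at least $\frac32\log T-O(1)$.

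The lattice $\Z^4/\Lambda_W$ has bounded shape and covolume $\asymp1/A$. It has $\gg AC^2$ primitive vectors $\bar z$ with $C/2\le|\bar z|\le C$. The covering radius of $\Lambda_W$ is $O(A^{1/2})=O(C)$. Hence, for a suitable constant $K$, each $\bar z$ has $\gg C^2/A$ lifts $z\in\Z^4$ with $|z|\le KC$. This gives $\gg C^4$ primitive vectors. For $\eta$ small, $\gg C^4$ of them are not exceptions in Lemma~\ref{lem:projective} with $R=KC$. For these vectors, $Q=[z]$ satisfies $\mu_{\min}(T_Q\Pj^3)\ge\frac43\log C-O(1)$.

Let $\mathcal P(A,T,C)$ consist of the resulting points $y=(W,q,Q)$. Then (i) holds.

Since $\bar z$ is primitive, $Q$ lies outside $\Pj(W)$ modulo every prime. Since $|\bar z|\ge|z|/(2K)$, its real distance from $\Pj(W)$ is bounded below. All our points therefore lie in one compact subset of $U(\A_\Q)$, independent of $A,T,C$. Assertion (ii) now follows from (S2), Lemma~\ref{lem:etale} and Proposition~\ref{prop:hilb-geometry}(i).

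Finally, $(v,w,q,z)\mapsto\phi(y)$ is a dominant rational map from affine $15$-space. Some nonzero polynomial, depending only on $Z$, vanishes at every tuple mapping into $Z$. Our tuples lie in a box of volume $O(A^4T^3C^4)$ whose sides have length $\gg\min\{A^{1/2},T\}$. The elementary bound for integer zeros of a polynomial in a box gives (iii).
\end{proof}

\section{Counting collinear triples}\label{sec:collinear}

In this section and the next, $n\ge7$, $X=X_n$ and $X^\circ=X_n^\circ$.

\subsection{Divisors and Peyre's constant}

The group $\Pic X$ has as a basis the Pl\"ucker class $\sigma$ and the class $\xi$ of $\cO(1)$. The corresponding heights are $H(W)$ and $\|f\|$. The discriminant divisor $\Delta=X\setminus X^\circ$ is irreducible of class $4\xi+6\sigma$. The relative Euler sequence gives
\[
 -K_X=n\sigma+(4\xi+6\sigma)=(n-6)\sigma+4(\xi+3\sigma).
\]
The first expression shows that $H_1^nH_2^4$ is an anticanonical height. Since $S\otimes\det S^\vee\simeq S^\vee$, the class $\xi+3\sigma$ is globally generated and relatively ample. The second expression then shows that $X$ is Fano.

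Let $P\subset\Pj(\Hom(\Q^2,\Q^n))$ be the open set of injective maps. Its complement has codimension $n-1$, so $P(\C)$ is simply connected and $P$ has Picard rank one. Transporting the form $st(s+t)$ to the image of a map defines an \'etale Galois cover
\begin{equation}\label{eq:cover}
 P\longrightarrow X^\circ\qquad\text{with group }S_3.
\end{equation}
The action of $\gl_n$ at $(W,f)$ depends only on restriction to $W$. It thus gives a morphism of vector bundles on $X$,
\begin{equation}\label{eq:action}
 \Hom(S,\cO^n)\longrightarrow TX.
\end{equation}
This morphism is defined over $\Z$. By \eqref{eq:cover}, it is surjective over $X^\circ$, and its kernel there is spanned by the inclusion $S\subset\cO^n$.

Put $c_F=3\pi^2/(4\zeta(4))$.

\begin{lemma}\label{lem:constant}
The effective cone of $X$ is spanned by $\sigma$ and $\Delta$. Moreover, $\tau_X=4nc_Gc_F$ and $c_X=c_Gc_F$.
\end{lemma}

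\begin{proof}
Lines in the fibres of $X\to\Gr(2,n)$ have $\sigma$-degree zero. A general line of $\Pj^{2n-1}$ lies in $P$, and its image in $X$ has $\Delta$-degree zero. Both families pass through a general point, which determines the effective cone.

The change of variables from $(h_\sigma,h_\xi)$ to $(\log H_1,\log H_2)$ has determinant one. Peyre's factor $\alpha(X)$ is therefore $\int_{y_1,y_2\ge0}e^{-ny_1-4y_2}\,dy=1/(4n)$.

At each prime, $\#X(\mathbb F_p)=\#\Gr(2,n)(\mathbb F_p)\cdot\#\Pj^3(\mathbb F_p)$. At the real place, orthonormal coordinates identify every metrized fibre with $\Pj^3$ and the norm $\|\cdot\|$. By Fubini's theorem, $\tau_X$ is the product of the Tamagawa numbers of $\Gr(2,n)$ and of this $\Pj^3$. Peyre's formula holds for both factors \cite{Pey95}, so the first number is $nc_G$. The unit ball of $\|\cdot\|$ has volume $3\pi^2/2$, so $\Pj^3$ has asymptotically $c_FT^4$ points of height at most $T$. The second number is thus $4c_F$. Finally, $c_X=\alpha(X)\tau_X$.
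\end{proof}

\subsection{Reduced coordinates and freeness}

For each plane $W$, fix a reduced basis $v,w$ of $\widehat\Lambda_W$ with $|v|=r=r(W)$. In suitable orthonormal coordinates, $v=(r,0)$ and $w=(\beta,1/r)$ with $|\beta|\le r/2$. Regard $f$ as an integral form on $\widehat\Lambda_W$, so that its norm is $H_2(W,f)$. Write
\[
 f(sv+tw)=f_0s^3+f_1s^2t+f_2st^2+f_3t^3,\qquad f_i\in\Z.
\]
Its coefficients in the orthonormal coordinates are
\begin{equation}\label{eq:triangular}
 g_i=r^{2i-3}f_i+(\text{a linear form in }f_0,\dots,f_{i-1}).
\end{equation}

We call a point of $X^\circ(\Q)$ of \emph{type I} if $f_0\ne0$, and of \emph{type II} otherwise. A form of type II is reducible and has discriminant $f_1^2(f_2^2-4f_1f_3)$, so $f_1\ne0$. By \eqref{eq:triangular},
\begin{equation}\label{eq:types}
 H_2\ge r^{-3}\quad\text{in type I},\qquad
 H_2\ge\frac{|f_1|}{\sqrt3\,r}\quad\text{in type II}.
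\end{equation}
In particular, $H_2\gg1/r\gg1$ on $X^\circ(\Q)$.

\begin{lemma}\label{lem:free}
Every $x\in X^\circ(\Q)$ satisfies
\[
 \mu_{\min}(T_xX)\ge\tfrac12\log H_1(x)-\log H_2(x)-O(1).
\]
\end{lemma}

\begin{proof}
The first minimum of $\Lambda_W$ is $rH_1^{1/2}\gg H_1^{1/2}/H_2$. Hence $\Hom(\Lambda_W,\Z^n)$ is spanned by vectors of length $O(H_2/H_1^{1/2})$. The map \eqref{eq:action} is integral and has bounded norm on the compact space $X(\R)$. It is surjective over $\Q$ at $x$. Apply (S1).
\end{proof}

\subsection{The main body and the cusp}

Let $N^\irr(A,T)$ and $N^\red(A,T)$ count the points of $X^\irr$ and $X^\red$ with $H_1\le A$ and $H_2\le T$.

\begin{proposition}\label{prop:boxes}
\begin{enumerate}
\item Both counts are $O(A^nT^4)$ for all $A,T>0$.
\item As $A,T\to\infty$, we have $N^\irr(A,T)\sim c_XA^nT^4$.
\item As $T\to\infty$ and $A/T^2\to0$, we have $N^\red(A,T)=o(A^nT^4)$.
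\item As $T\to\infty$ and $A/T^2\to\infty$, we have $N^\red(A,T)\sim\sqrt3\,c_XA^nT^4$.
\end{enumerate}
\end{proposition}

\begin{proof}
The counts vanish unless $A\ge1$ and $T\gg1$, which we assume.

\emph{Type I.} If $W$ carries a point of type I with $H_2\le T$, then \eqref{eq:types} shows that all four diagonal entries $r^{2i-3}$ in \eqref{eq:triangular} are $O(T)$. Their product is one, so $W$ carries $O(T^4)$ such points. The total is $O(A^nT^4)$. By Lemma~\ref{lem:cusp}(i), the planes with $r\le\rho$ contribute $O(\rho^2A^nT^4)$.

Fix $\rho>0$. For $r>\rho$, the norms $(f_0,\dots,f_3)\mapsto H_2$ lie in a compact family, and their unit balls have volume $3\pi^2/2$. Each such plane therefore carries $(c_F+o(1))T^4$ primitive pairs $\pm f$ with $H_2\le T$, uniformly as $T\to\infty$. By Hilbert irreducibility, only $o(T^4)$ integral cubic forms with coefficients $O_\rho(T)$ are reducible.

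Use \eqref{eq:schmidt}, and then let $\rho\to0$. Every irreducible form has type I, so this proves (ii). It also shows that the reducible points of type I number $o(A^nT^4)$ as $T\to\infty$, uniformly in $A$.

\emph{Upper bounds in type II.} Choose the sign of $f$ so that $f_1>0$. Then $1\le f_1\le\sqrt3\,rT$. By \eqref{eq:triangular}, a plane carries
\[
 O\bigl(rT\cdot Tr^{-1}\cdot Tr^{-3}\bigr)=O(T^3r^{-3})
\]
points of type II. By Lemma~\ref{lem:cusp}(i), the planes with $\rho/2<r\le\rho$ contribute
\begin{equation}\label{eq:dyadic}
 O(A^nT^3/\rho).
\end{equation}
Only the range $\rho\gg\max\{T^{-1},A^{-1/2}\}$ occurs. Dyadic summation gives the total $O(A^nT^3\min\{T,A^{1/2}\})$. This proves (i) and (iii).

\emph{The main term in type II.} Fix a large $K$. By \eqref{eq:dyadic}, the planes with $r>K/T$ contribute $O(A^nT^4/K)$. Consider a plane with $z=rT\in[1/\sqrt3,K]$, and fix $f_1=k$ with $1\le k\le\sqrt3\,z$. The condition $H_2\le T$ places $(g_2,g_3)$ in an ellipse of area
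\[
 \pi\sqrt3\,T^2\Bigl(1-\frac{k^2}{3z^2}\Bigr).
\]
The pairs $(g_2,g_3)$ range over a translate of a lattice that has an $r\times r^3$ rectangle as a fundamental domain. M\"obius inversion over the divisors of $k$ imposes $\gcd(k,f_2,f_3)=1$, with density $\varphi_2(k)=\prod_{p\mid k}(1-p^{-2})$. The boundary contributes $O_K(Tr^{-3})$ points. At most $O(T/r)$ pairs have $f_2^2=4kf_3$. The plane therefore carries $T^6\Phi(z)+O_K(T^4)$ points of type II, where
\[
 \Phi(z)=\frac{\pi\sqrt3}{z^4}\sum_{k\ge1}\varphi_2(k)\max\Bigl\{0,1-\frac{k^2}{3z^2}\Bigr\}.
\]
This function is continuous and vanishes for $z\le1/\sqrt3$.

Now let $T\to\infty$ and $A/T^2\to\infty$. By Lemma~\ref{lem:cusp}(ii), for each fixed $z>0$,
\[
 T^2A^{-n}N(A,z/T)\longrightarrow\frac3\pi c_Gz^2.
\]
Hence the planes with $r\le K/T$ contribute
\[
 \Bigl(\frac6\pi c_G\int_0^K\Phi(z)\,z\,dz+o(1)\Bigr)A^nT^4.
\]
We have
\[
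 \int_{k/\sqrt3}^\infty\Bigl(1-\frac{k^2}{3z^2}\Bigr)\frac{dz}{z^3}=\frac3{4k^2},
 \qquad
 \sum_{k\ge1}\frac{\varphi_2(k)}{k^2}=\frac{\zeta(2)}{\zeta(4)}.
\]
As $K\to\infty$, the coefficient therefore tends to $6\sqrt3\,c_G\cdot\frac34\zeta(2)/\zeta(4)=\sqrt3\,c_Gc_F$. This proves (iv).
\end{proof}

\section{Adjoint rigid maps}\label{sec:thin}

We work over $\C$. Let $Y$ be a smooth connected projective variety of positive dimension. Let $g:Y\to X$ be generically finite onto its image $V$, and suppose that $V$ meets $X^\circ$. Put $c=\dim X-\dim Y$.

Given line bundles $N_i$ on $Y$ and maps $\theta_i:N_i\to g^*TX$, the wedge product of $\det(dg)$ with $\theta_1,\dots,\theta_c$ is a map
\begin{equation}\label{eq:wedge}
 N_1\otimes\dots\otimes N_c\longrightarrow\cO_Y(D_g).
\end{equation}
It is nonzero exactly when the $\theta_i$ span the normal space of $V$ at a general point. The vector fields from $\gl_n$ span $TX$ over $X^\circ$, so
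\begin{equation}\label{eq:effective}
 h^0(Y,D_g)\ge1.
\end{equation}

For the rest of this section, assume that $\kappa(D_g)=0$. We write $D_g$ also for the unique effective divisor in its class, and $Y^\circ$ for the complement of its support.

\subsection{The image}

For a one-dimensional subspace $p\subset\C^n$, let $X_p=\{(W,f):W\supset p\}$. This is a $\Pj^3$-bundle over $\Pj^{n-2}$. Its normal bundle is $\Hom(p,\cO^n/S)$, which has determinant $\sigma$. A complement to $p$ gives $S|_{X_p}=\cO\oplus\cO(-\sigma)$. The coefficients of $f$ then become sections $f_i$ of $\xi+i\sigma$, for $0\le i\le3$, and $f_0$ vanishes exactly when $p$ is a root of $f$.

Put $V_p=\{f_0=0\}\subset X_p$. This is a $\Pj^2$-bundle over $\Pj^{n-2}$. The determinant of its normal bundle in $X$ is $\xi+\sigma$, the class of the divisor $\{f_1=0\}$.

\begin{lemma}\label{lem:image}
The image $V$ is $X$, a fibre of $X\to\Gr(2,n)$, or some $V_p$.
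\end{lemma}

\begin{proof}
Assume $c>0$. We draw two consequences from $h^0(Y,D_g)=1$.

First, suppose that $\theta:N\to g^*TX$ and $h^0(Y,N)\ge2$. Then $\theta$ is generically tangent to $V$. Otherwise, $\theta$ and $c-1$ elements of $\gl_n$ would give a nonzero map $N\to\cO_Y(D_g)$ in \eqref{eq:wedge}.

Second, the map $\bigwedge^c\gl_n\to H^0(Y,D_g)\simeq\C$ is a nonzero alternating form $\omega$. Let $y\in Y^\circ$ with $x=g(y)\in X^\circ$. Then $dg$ is injective at $y$, and $\omega$ is the pullback of a volume form under the surjection $\gl_n\to T_xX/dg(T_yY)$. The kernel of this surjection is therefore the kernel $\mathfrak q$ of $\omega$. In particular, it does not depend on $y$.

Let $p$ be the intersection of the planes $W$ belonging to all these points $x$. By \eqref{eq:action}, $\mathfrak q$ contains every endomorphism vanishing on one of these planes. It thus contains every endomorphism vanishing on $p$. Since $c>0$, we have $p\ne0$.

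If $\dim p=2$, then $V$ lies in a fibre $\Pj^3$. The tangent bundle of this fibre is a quotient of $\cO(1)^4$, and $h^0(Y,g^*\cO(1))\ge2$. The first consequence gives $V=\Pj^3$.

Suppose that $\dim p=1$, so that $V\subset X_p$. At a general point, $T_xV$ contains the image of $\Hom(W/p,\C^n)$. This image has dimension $n$ and surjects onto the tangent space of $\Pj^{n-2}$. Hence $\dim V\ge n$, $V$ dominates $\Pj^{n-2}$, and $h^0(Y,g^*\sigma)\ge2$.

If $V=X_p$, then $D_g-g^*\sigma$ is the effective ramification class of $Y\to X_p$. This contradicts $h^0(Y,D_g)=1$. Thus $V$ is a divisor in $X_p$.

Suppose that $f_0$ does not vanish on $V$. Then $h^0(Y,g^*(\xi+i\sigma))\ge2$ for $i=1,2,3$. By the relative Euler sequence, these three line bundles span the vertical tangent space wherever $f_0\ne0$. That space is then tangent to $V$, which gives $\dim V=n+1$. This contradiction shows that $V=V_p$.
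\end{proof}

In each case $V$ is smooth, and
\begin{equation}\label{eq:adjoint}
 D_g=R_g+g^*D_V,
\end{equation}
where $R_g$ is the ramification divisor of $Y\to V$. Here $D_V=0$ in the first two cases, and $D_V=\{f_1=0\}$ for $V_p$.

\subsection{The covers}

Let $\widetilde V$ be the normalization of $V$ in the function field of $Y$. By \eqref{eq:adjoint} and Zariski's main theorem, $Y^\circ$ is an open subset of $\widetilde V$. It is \'etale over $V\setminus D_V$.

\begin{lemma}\label{lem:unramified}
The finite map $\widetilde V\to V$ is \'etale over every open orbit of a connected algebraic group acting on $V$.
\end{lemma}

\begin{proof}
The class $-g^*K_X$ is big and semiample. Choose an effective $\Q$-divisor $\Theta$ in this class such that $(Y,\Theta)$ is klt. A klt pair with big boundary and pseudoeffective log canonical class has a log terminal model, on which that class is semiample \cite[Theorem~1.2 and Corollary~3.9.2]{BCHM10}. We obtain a birational contraction $Y\dashrightarrow Y'$ to a normal projective variety. The pushforward of $D_g$ is effective, semiample and of Iitaka dimension zero, so it is zero. Thus every component of $R_g$ is contracted.

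A vector field on $V$ lifts to a rational vector field on $Y$ that is regular outside $R_g$. On $Y'$, the lift is regular in codimension one, and hence everywhere by normality. It integrates to a one-parameter group of automorphisms of $Y'$ covering the flow on $V$. The flow therefore lifts to $\widetilde V$ and preserves its branch locus. A proper closed invariant subset cannot meet an open orbit.
\end{proof}

\begin{proposition}\label{prop:rigid}
Suppose that $g$ is thin and $\kappa(D_g)=0$. Then one of the following holds.
\begin{enumerate}
\item The group $\Pic Y^\circ$ has rank at most one.
\item The map $g$ is dominant of degree three, and $\Pic(X)_\R\to\Pic(Y^\circ)_\R$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $V\ne X$. By Lemma~\ref{lem:image}, $V\setminus D_V$ is either $\Pj^3$ or the total space of $\cO(1)\oplus\cO(2)$ over $\Pj^{n-2}$. Both spaces are simply connected and have Picard rank one. Both are orbits of connected groups acting on $V$: in the second case, use $\mathrm{GL}_{n-1}$ and translation by global sections. By Lemma~\ref{lem:unramified}, $\widetilde V=V$. Hence $Y^\circ$ is open in $V\setminus D_V$, and (i) holds.

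Suppose now that $V=X$. By Lemma~\ref{lem:unramified} and \eqref{eq:cover}, the part of $\widetilde V$ over $X^\circ$ is $P/\Gamma$ for a subgroup $\Gamma\subset S_3$. This subgroup is proper because $g$ is thin.

If $\Gamma\subset A_3$, then $\widetilde V\to X$ is a nontrivial Galois cover. Since $X$ is simply connected, purity shows that its branch locus is $\Delta$. The Galois group is transitive on fibres, so the cover is ramified at every point over $\Delta$. Thus $Y^\circ\subset P/\Gamma$, and (i) holds.

Otherwise $\Gamma$ has order two, and $\widetilde V$ is the variety of cubic forms with a marked root,
\[
 X'=\Pj(S)\times_{\Gr(2,n)}\Pj(\Sym^2S^\vee).
\]
A point $(W,p,q)$ maps to the product of $q$ and the linear form vanishing on $p$. Let $\xi_1,\xi_2$ be the classes of $\cO(1)$ on the two factors. Together with $\sigma$, they form a basis of $\Pic X'$. The class $\xi$ pulls back to $\xi_1+\xi_2-\sigma$. The ramification divisor $R=\{q(p)=0\}$ has class $2\xi_1+\xi_2$. Hence $R$ and the pullback of $\Pic X$ span $\Pic(X')_\R$. Since $Y^\circ\subset X'\setminus R$, assertion (ii) follows.
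\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The counting theorems}

\begin{proof}[Proof of Theorem~\ref{thm:hilb}]
Take $M$ larger than the errors in the height estimates of Proposition~\ref{prop:points}(ii). Fix a small $\eta>0$.

For (i), let $A$ run over the powers of two between $B^{(4/7-\eta)u_1}$ and $B^{4u_1/7}$. Put $T=B^{u_2}$ and $C=B^{u_1}/A$. Then $C\ge B^{3u_1/7}\ge A^{1/2}$. Every $x\in\phi(\mathcal P(A,T,C))$ has $\bh(x)\in\cD_B$ and
\begin{gather*}
 h(x)=(4u_1+3u_2)\log B+O(1),\\
 \mu_{\min}(T_x\sH)\ge\min\bigl\{(\tfrac47-\eta)u_1,\ \tfrac32u_2\bigr\}\log B-O(1).
\end{gather*}
Hence $\ell(x)\ge\ell_u-\varepsilon$ when $\eta$ is small and $B$ is large. There are $\gg\log B$ choices of $A$. They give disjoint sets, each with $\gg B^{4u_1+3u_2}$ elements. By Proposition~\ref{prop:points}(iii), a proportion $1-o(1)$ of these elements map into $\mathscr U$. Since $\phi$ is at most three-to-one, (i) follows.

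For (ii), let $A,T$ run over the powers of two with
\[
 |\log A-\tfrac19\log B|\le\eta\log B,\qquad
 |\log T-\tfrac2{27}\log B|\le\eta\log B.
\]
Define $C$ by $A^4T^3C^4=c_0B$, where $c_0>0$ is a small constant. Then $\log C=(\frac1{12}+O(\eta))\log B$, so $C\ge A^{1/2}$. The resulting points satisfy $h(x)\le\log B$ and $\mu_{\min}(T_x\sH)\ge(\frac19-O(\eta))\log B$. Thus $\ell(x)\ge1-\varepsilon$ for small $\eta$. There are $\gg(\log B)^2$ pairs $(A,T)$, each giving $\gg B$ points. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The value of $c_X$ is given by Lemma~\ref{lem:constant}, and (ii) follows from Lemma~\ref{lem:free}.

For (i), apply Proposition~\ref{prop:boxes} with $A=B^{u_1}e^{y_1}$ and $T=B^{u_2}e^{y_2}$, for fixed $y_1,y_2$. Since $\tau_X=4nc_X$, the function $c_Xe^{ny_1+4y_2}$ is the distribution function of the measure $\tau_Xe^{ny_1+4y_2}\,dy$. Inclusion and exclusion proves (i) for rectangles $\cD$. Approximation from inside and outside by unions of rectangles proves it in general.

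For (iii), fix $\vartheta>1$, and divide the points into slices $T<H_2\le\vartheta T$, where $T$ runs over the powers of $\vartheta$. Since $H_1\ge1$ and $H_2\gg1$, only the range $1\ll T\le B^{1/4}$ occurs. Put $A=(B/T^4)^{1/n}$. Within a slice,
\[
 H_1\le\vartheta^{-4/n}A\ \Longrightarrow\ H\le B\ \Longrightarrow\ H_1\le A.
\]
Every slice contributes $O(B)$ by Proposition~\ref{prop:boxes}(i). We may therefore discard the $O_\vartheta(\log\log B)$ slices with
\[
 T\le\log B,\qquad A\le\log B,\qquad\text{or}\qquad(\log B)^{-1}\le A/T^2\le\log B.
\]
By Proposition~\ref{prop:boxes}(ii), the number of irreducible points in each remaining slice lies between
\[
 (1-\vartheta^{-4}+o(1))c_XB\qquad\text{and}\qquad(\vartheta^4-1+o(1))c_XB.
\]
There are $(1+o(1))\log B/(4\log\vartheta)$ slices. Letting $B\to\infty$ and then $\vartheta\to1$ gives the first formula.

For reducible points, the same bounds hold with an additional factor $\sqrt3$ when $A>T^2$. When $A<T^2$, a slice contributes $o(B)$. The condition $A>T^2$ is equivalent to $T<B^{1/(2n+4)}$, which holds for a proportion $2/(n+2)+o(1)$ of the slices. This gives the second formula.
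\end{proof}

\subsection{The geometric exceptional set}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Extending scalars to $\C$ preserves $a(Y)$ and $\kappa(D_g)$, and can only enlarge $\cF(Y)$. We may therefore work over $\C$. By \eqref{eq:effective}, $a(Y)\le1$ and $\kappa(D_g)\ge0$. Assume that $a(Y)=1$, so that $D_g$ is not big.

Suppose first that $\kappa(D_g)=0$. A class $\gamma\in\cF(Y)$ has degree zero on every component of $D_g$. It is thus a linear form on $\Pic(Y^\circ)_\R$. In case (i) of Proposition~\ref{prop:rigid}, this gives $b(Y)\le1$. In case (ii), $g_*$ is injective on the span of $\cF(Y)$. Then $b(Y)\le2$ and $g$ is not face contracting.

It remains to show that $b(Y)\le1$ when $\kappa(D_g)>0$. The invariants $a$ and $b$ are unchanged by birational modifications \cite[Propositions~2.7 and~2.10]{HTT15}. We may thus assume that the Iitaka fibration is a morphism $\psi:Y\to\Sigma$, with
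\[
 mD_g\sim\psi^*N+E
\]
for some $m\ge1$, an ample divisor $N$ on $\Sigma$, and an effective divisor $E$. The geometric generic fibre $Y_{\bar\eta}$ is smooth and connected, and $D_g$ has Iitaka dimension zero on it \cite[Theorem~2.1.33]{Laz04}. Also $0<\dim Y_{\bar\eta}<\dim X$.

The ground field of this fibre is isomorphic to $\C$. Its map to $X$ is generically finite onto a proper subvariety meeting $X^\circ$, and its adjoint class is the restriction of $D_g$. Proposition~\ref{prop:rigid} gives $\rk\Pic(Y_{\bar\eta}\setminus E)\le1$. By taking norms, the map from $\Pic(Y_\eta\setminus E)$ to this group has torsion kernel. Hence $\rk\Pic(Y_\eta\setminus E)\le1$.

A class $\gamma\in\cF(Y)$ has degree zero on $\psi^*N$ and on every component of $E$. Every prime divisor that does not dominate $\Sigma$ lies in a member of some multiple of $\psi^*N$, so $\gamma$ has degree zero on it too. Therefore $\gamma$ is a linear form on $\Pic(Y_\eta\setminus E)_\R$, and $b(Y)\le1$.
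\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lst}]
We have $\rk\Pic X_n=2$. By Theorem~\ref{thm:thin}, no map occurring in the definition of $Z_{\mathrm{geom}}$ has image meeting $X_n^\circ$. The lower bound is the sum of the two formulas in Theorem~\ref{thm:count}(iii).
\end{proof}

\begin{remark}
The points of $X^\red$ come from the non-Galois cover $X'\to X_n$. This cover is adjoint rigid. Indeed, $H^0(X',mR)$ is the space of sections of $\Sym^{2m}S^\vee\otimes\Sym^m(\Sym^2S)$ on the Grassmannian. By the Borel--Weil theorem only the trivial summand has sections, and it occurs once. Corollary~\ref{cor:lst} thus shows that non-Galois adjoint rigid covers, which \cite{LT26a} treats as exceptional over function fields, must also be removed over $\Q$. For $X_n^\circ$, Theorem~\ref{thm:count} shows that removing this one cover is enough.
\end{remark}

\begin{thebibliography}{BCHM10}
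\small

\bibitem[BCHM10]{BCHM10}
C. Birkar, P. Cascini, C.~D. Hacon and J. McKernan, Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} \textbf{23} (2010), 405--468.

\bibitem[BHW22]{BHW22}
T. Browning, T. Horesh and F. Wilsch, Equidistribution and freeness on Grassmannians. \emph{Algebra Number Theory} \textbf{16} (2022), 2385--2407.

\bibitem[Bon24]{Bon24}
N. Bongiorno, Multi-height analysis of rational points of toric varieties. Preprint (2024), arXiv:2412.04226.

\bibitem[BS20]{BS20}
T. Browning and W. Sawin, Free rational points on smooth hypersurfaces. \emph{Comment. Math. Helv.} \textbf{95} (2020), 635--659.

\bibitem[BT96]{BT96}
V.~V. Batyrev and Y. Tschinkel, Rational points on some Fano cubic bundles. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{323} (1996), 41--46.

\bibitem[Dav51]{Dav51}
H. Davenport, On the class-number of binary cubic forms I. \emph{J. London Math. Soc.} \textbf{26} (1951), 183--192.

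\bibitem[Di26]{Di26}
R. Di, Effective joint equidistribution of subspaces of bounded height in rigid adelic spaces. Preprint (2026), arXiv:2608.30608.

\bibitem[DY22]{DY22}
R. Darda and T. Yasuda, The Batyrev--Manin conjecture for DM stacks. arXiv:2207.03645.

\bibitem[FMT89]{FMT89}
J. Franke, Y.~I. Manin and Y. Tschinkel, Rational points of bounded height on Fano varieties. \emph{Invent. Math.} \textbf{95} (1989), 421--435.

\bibitem[Gao26]{Gao26}
R. Gao, The geometric exceptional set for Fano threefolds. Preprint (2026), arXiv:2610.23024.

\bibitem[HdS25]{HdS25}
Z. Huang and N. de Saxc\'e, Local distribution of rational points in flag varieties. Preprint (2025), arXiv:2510.09954.

\bibitem[HK23]{HK23}
T. Horesh and Y. Karasik, Equidistribution of primitive lattices in $\R^n$. \emph{Q. J. Math.} \textbf{74} (2023), 1253--1294.

\bibitem[HTT15]{HTT15}
B. Hassett, S. Tanimoto and Y. Tschinkel, Balanced line bundles and equivariant compactifications of homogeneous spaces. \emph{Int. Math. Res. Not. IMRN} (2015), 6375--6410.

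\bibitem[Laz04]{Laz04}
R. Lazarsfeld, \emph{Positivity in algebraic geometry I}. Springer, Berlin, 2004.

\bibitem[LS24]{LS24}
D. Loughran and T. Santens, Malle's conjecture and Brauer groups of stacks. Preprint (2024), arXiv:2412.04196.

\bibitem[LST22]{LST22}
B. Lehmann, A.~K. Sengupta and S. Tanimoto, Geometric consistency of Manin's conjecture. \emph{Compos. Math.} \textbf{158} (2022), 1375--1427.

\bibitem[LT26a]{LT26a}
B. Lehmann and S. Tanimoto, Geometric Manin's conjecture in characteristic $p$. Preprint (2026), arXiv:2601.09227.

\bibitem[LT26b]{LT26b}
B. Lehmann and S. Tanimoto, A counterexample to Manin's Conjecture for almost Fano varieties. Preprint (2026), arXiv:2611.08890.

\bibitem[Pey95]{Pey95}
E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano. \emph{Duke Math. J.} \textbf{79} (1995), 101--218.

\bibitem[Pey03]{Pey03}
E. Peyre, Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa. \emph{J. Th\'eor. Nombres Bordeaux} \textbf{15} (2003), 319--349.

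\bibitem[Pey17]{Pey17}
E. Peyre, Libert\'e et accumulation. \emph{Doc. Math.} \textbf{22} (2017), 1615--1659.

\bibitem[Pey21]{Pey21}
E. Peyre, Beyond heights: slopes and distribution of rational points. In \emph{Arakelov geometry and Diophantine applications}, Lecture Notes in Mathematics, vol.~2276, pp.~215--279. Springer, Cham, 2021.

\bibitem[Saw20]{Saw20}
W. Sawin, Freeness alone is insufficient for Manin--Peyre. Preprint (2020), arXiv:2001.06078.

\bibitem[Sch68]{Sch68}
W.~M. Schmidt, Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height. \emph{Duke Math. J.} \textbf{35} (1968), 327--339.

\bibitem[SSSW21]{SSSW21}
A. Shankar, A. Siad, A. Swaminathan and X. Wang, Geometry-of-numbers methods in the cusp. arXiv:2110.09466.

\end{thebibliography}
\end{document}
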